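\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathrm{R}}
\newcommand{\C}{\mathrm{C}}
\newcommand{\K}{\mathrm{K}}
\newcommand{\bR}{\mathbf{R}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\bK}{\mathbf{K}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Deg}{Deg}
\DeclareMathOperator{\Pol}{Pol}

\begin{document}

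\title[Roadmaps of nearly optimal complexity]{Roadmaps of nearly optimal complexity for sign conditions on a variety}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\R$ be a real closed field and $V\subset\R^k$ a variety of real dimension at most $k'$, defined by polynomials of degree at most $d_0$. Barone and Basu showed that the sign conditions of $s$ polynomials of degree at most $d$, where $d\ge d_0$, have at most $O(1)^kB$ connected components on $V$, with
\[ B=(2d_0)^{k-k'}(2sd)^{k'}. \]
We prove that these components have roadmaps of degree $(k^{k'}B)^{O(\log\log k')}$, and give a probabilistic algorithm which computes them within the same bound. The bound becomes polynomial in $B$ when $k'\le k^{1-\theta}$ or $\log(sd)\ge k^\theta$ for a fixed $\theta>0$. No smoothness or boundedness is assumed.

For an arbitrary real algebraic set defined in degree $d$, we obtain the bounds $(kd)^{O(k\log\log k)}$ and $2^{O(k^{1+\theta})}d^{O(k)}$. In the second one the exponent of $d$ has the optimal order. The best previous exponents of $d$ in the cost of a roadmap were $O(k\log^2k)$ for arbitrary algebraic sets and $O(k\log k)$ for smooth ones.
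\end{abstract}

\maketitle

\section{Introduction}

Fix a real closed field $\R$, with algebraic closure $\C$. Let $\cP,\cQ\subset\R[X_1,\dots,X_k]$ be finite, and let $V\subset\R^k$ be the zero set of $\cQ$. A sign condition $\sigma\in\{0,1,-1\}^{\cP}$ determines the set
\[ \mathcal R(\sigma,V)=\{x\in V\mid \operatorname{sign}P(x)=\sigma(P)\text{ for all }P\in\cP\}. \]
More generally, we call $S\subset V$ \emph{$\cP$-locally closed} if
\begin{equation}\label{eqn:S}
S=\{x\in V\mid \Phi(x)\wedge\Psi(x)\},
\end{equation}
where $\Phi$ is built with $\wedge$ and $\vee$ from atoms $\pm P\ge0$, and $\Psi$ is built in the same way from atoms $\pm P>0$, with $P\in\cP$. Either formula may be absent. Thus $V$ and all the sets $\mathcal R(\sigma,V)$ are $\cP$-locally closed.

Paths, connectedness and components are always meant in the semi-algebraic sense. The \emph{degree} of a set is the sum of the degrees of the irreducible components of its Zariski closure. Logarithms are to base $2$.

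A \emph{roadmap} of $S$ is a semi-algebraic subset of $S$ of dimension at most one whose intersection with every component of $S$ is non-empty and connected. A roadmap through prescribed points reduces three questions to questions about a graph: how many components $S$ has, whether two points lie in the same component, and how to move from one to the other. This paper asks whether roadmaps can be made about as simple as the bounds on the number of components allow.

\subsection{History and prior results}

A real variety defined in degree $d$ has $O(d)^k$ components, by the theorem of Ole{\u\i}nik, Petrovski{\u\i}, Thom and Milnor. Barone and Basu \cite{BB} separated the roles of $\cP$ and $\cQ$. Suppose that $V$ has real dimension at most $k'$, that $\cQ$ has degrees at most $d_0$, and that $\cP$ consists of $s$ polynomials of degrees at most $d$, with $d\ge d_0$. They proved that the sets $\mathcal R(\sigma,V)$ have at most
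\begin{equation}\label{eqn:BB}
O(1)^k\,d_0^{k-k'}(sd)^{k'}
\end{equation}
components in total.

A point in each component of a variety can be found with $d^{O(k)}$ operations \cite{BPRbook}. It is a long-standing problem to achieve the same for roadmaps. Cylindrical decomposition gives a doubly exponential bound \cite{SchSh}. Canny \cite{Canny} introduced roadmaps and obtained singly exponential complexity; see also \cite{GV}. Basu, Pollack and Roy \cite{BPR00} gave a deterministic algorithm of complexity $s^{k'+1}d^{O(k^2)}$ for semi-algebraic subsets of a variety.

Later progress concerned algebraic sets. Safey El Din and Schost \cite{SS11} reached $(kd)^{O(k\sqrt k)}$ for smooth bounded hypersurfaces, and $d^{O(k\sqrt k)}$ was obtained for all algebraic sets in \cite{BRSS}. The best bound for arbitrary algebraic sets is
\[ (k^{\log k}d)^{O(k\log^2k)}, \]
due to Basu and Roy \cite{BR}. For smooth bounded sets of dimension $k'$ given by a reduced regular sequence, the probabilistic algorithm of Safey El Din and Schost \cite{SS17} has cost and output degree
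\[ (kd)^{O(k\log k')}. \]
The boundedness hypothesis was removed in \cite{PSS}. To our knowledge, even the existence of roadmaps of degree $c(k)\,d^{O(k)}$, with an arbitrary function $c$, was not known.

\subsection{Main result}

\begin{notation}\label{not:main}
Throughout, $k\ge2$, $1\le k'\le k$, $1\le d_0\le d$ and $s\ge1$. The polynomials in $\cQ$ have degree at most $d_0$, and $V$ has real dimension at most $k'$. The family $\cP$ has at most $s$ elements, of degree at most $d$. We put
\[ B=(2d_0)^{k-k'}(2sd)^{k'}. \]
\end{notation}

We count arithmetic operations and sign tests in a subfield $\K\subset\R$ containing the coefficients. The word \emph{probabilistic} has the same meaning as in \cite{GLS,SS17}: the algorithm draws vectors of rational numbers, and it is correct provided each vector avoids a proper algebraic subset determined by the input and the earlier draws.

\begin{theorem}\label{thm:main}
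Let $r\ge1$ be an integer, and put
\[ \kappa=\bigl\lceil (k'+1)^{1/2^r}\bigr\rceil,\qquad N=k^{\kappa k'}B. \]
Let $A\subset\C^k$ be a set of $\nu\ge0$ points. There is an algebraic set $\Gamma\subset\C^k$, of dimension at most one and degree at most
\[ (\nu+1)\,N^{O(r)}, \]
which contains, for every $\cP$-locally closed set $S\subset V$, a roadmap of $S$ passing through $A\cap S$.

Suppose that $k'$ is given, that $\cP\cup\cQ$ is given by a straight-line program of length $L$ over $\K$, and that $A$ is given by a parametrization over $\K$ (Section~\ref{sec:solve}). Then a probabilistic algorithm computes $\Gamma$ with
\[ \bigl((\nu+1)\,L\,N^r\bigr)^{O(1)} \]
operations. It also computes a decomposition of $\Gamma\cap V$ into points and arcs, with their incidences and the signs of $\cP$ on them, in which each of these roadmaps can be read off by a graph search. All implied constants are absolute.
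\end{theorem}

The integer $r$ is at our disposal, and suitable choices give the following.

\begin{corollary}\label{cor:main}
In Theorem~\ref{thm:main}, the quantity $N^r$ can be replaced by
\begin{enumerate}
\item $(k^{k'}B)^{\log\log(k'+3)}$ in all cases;
\item $2^{O(k^{1+\theta})}B^{O(1)}$ in all cases;
\item $B^{O(1)}$ if $k'\le k^{1-\theta}$ or $\log(sd)\ge k^\theta$.
\end{enumerate}
Here $0<\theta<1$ is fixed, and the constants in (2) and (3) depend only on $\theta$.
\end{corollary}

\begin{proof}
For (1), take $r=\lceil\log\log(k'+3)\rceil$, so that $\kappa=2$. For the rest, take $r=\lceil\log(2/\theta)\rceil$, so that $\kappa\log k=O(k^\theta)$. Then $k^{\kappa k'}=2^{O(k^\theta k')}$, which gives (2). Since $B\ge\max\{2^k,(sd)^{k'}\}$, it also gives (3).
\end{proof}

\subsection{A few remarks}

\begin{remark}
For fixed $k$, a bound polynomial in $B$ is optimal up to the constant in the exponent. Indeed, let $k'$ divide $s$, and take $\cQ$ and $\cP$ to consist of products of linear factors $X_i-j$. A grid of $d_0^{k-k'}(sd/k')^{k'}$ points is then $\cP$-locally closed, and it is its own only roadmap.
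\end{remark}

\begin{remark}
We do not obtain $d^{O(k)}$ for all $k$ and $d$ simultaneously. That problem remains open when $k'$ is close to $k$ and $d$ is small compared with $k$. The degree bound in Theorem~\ref{thm:main} is unconditional, but the algorithm is probabilistic, unlike those of \cite{BPR00,BR}, and we do not analyse its bit complexity. The exponent of $s$ is also larger than in \cite{BPR00}.
\end{remark}

\begin{remark}
Some authors require a roadmap to meet every component of every fibre of $X_1$, so that query points can be attached later. We follow \cite{SS17} and prescribe the query points instead.
\end{remark}

\subsection{Outline of the proof of Theorem~\ref{thm:main}}

Recursive roadmap constructions use two moves. One passes to a polar variety. The other passes to the fibres of a projection over finitely many special points. The second move multiplies the degree by roughly the B\'ezout number of the whole variety, however small the dimension of the fibres may be. A balanced recursion nests $\log k'$ such moves, which accounts for the exponent $k\log k'$.

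The first move is much cheaper. In dimension $n$ it adds at most $n$ equations, whose degrees exceed the previous ones by a factor $k^{O(1)}$. So when $n$ is small compared with $k'$, we can afford a long tower of polar varieties, each inside the previous one. A tower of length $\ell$ has fibres of dimension about $n/\ell$. We use nested coordinate projections throughout the tower. Then all the fibres that a point needs are determined by its own coordinates, and the expensive move is paid for once per tower, not $\ell$ times. As the dimension falls we lengthen the towers, and the recursion ends after $O(\log\log k')$ rounds.

Iterated polar varieties are singular, and smoothing each one with a new infinitesimal would cancel the gain. We delete the singular loci instead, and define the next polar variety using a function that tends to infinity along the deleted set. Such a tower serves only generic points. We show that a special point can first be moved to a generic one along a parabola on which a Morse function decreases.

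Finally, we approximate $V$ by smooth sets of dimension at most $k'$, using three infinitesimals in all, and pass to the limit.

\subsection{Connection to prior work}

Combining polar varieties with recursion on fibres is the method of \cite{Canny,SS11,BRSS,BR,SS17}. Proper functions replace boundedness in \cite{PSS}. Leaving the critical points of a barrier function along eigenvectors of the Hessian is the idea behind the routing functions of Hong and others \cite{HRSS}, who follow gradient trajectories rather than algebraic curves. The repeated use of Jacobians, with degrees growing geometrically, resembles Khovanski{\u\i}'s use of Rolle's theorem \cite{Kh}. The approximation of a real variety by infinitesimally close polar varieties comes from \cite{BPR97,BB}, and Lemma~\ref{lem:approx} is a variant of it. Our contribution is the long tower with deleted singularities, the connectivity theorem for it, and the unbalanced recursion that it permits.

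Section~\ref{sec:prelim} collects standard tools, Section~\ref{sec:main} contains the proof, and Section~\ref{sec:app} gives some consequences.

\section{Certain preliminaries}\label{sec:prelim}

A statement holds for \emph{generic} $a\in\mathbb Q^n$ if it holds outside the zero set of a non-zero polynomial, whose coefficients may lie in any field of characteristic zero. Such vectors always exist. Successive generic choices are made in the order in which they are introduced.

\subsection{Infinitesimals and degrees}

Let
\[ \R_1=\R\la\eps\ra,\qquad \R_2=\R_1\la\eta\ra,\qquad \bR=\R_2\la\zeta\ra \]
be the real closed fields of algebraic Puiseux series, so that $0<\zeta\ll\eta\ll\eps\ll1$. Put $\bC=\bR[\sqrt{-1}]$ and $\bK=\K(\eps,\eta,\zeta)$. We write $\Ext$ for the extension of a semi-algebraic set to a larger real closed field. The map $\lim=\lim_\eta\lim_\zeta$ is defined on the elements of $\bR$ that are bounded over $\R_1$.

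We use two facts from \cite[Chapters 3 and 12]{BPRbook}. The image under $\lim$ of a connected semi-algebraic set bounded over $\R_1$ is semi-algebraic and connected. Elements of $\R_1$ are germs of semi-algebraic functions of $\eps$, and a first-order statement that holds for such germs holds for their values at all sufficiently small $\eps_0>0$ in $\R$.

Let $Z\subset\bC^h$ be an algebraic set defined over $\bK$. Regard $\eps,\eta,\zeta$ as variables, and let $\widetilde Z\subset\C^{3+h}$ be the zero set of all polynomials in $\K[\eps,\eta,\zeta,X]$ vanishing on $Z$. Put $\Deg Z=\deg\widetilde Z$. This bounds $\deg Z$ and also controls the dependence of $Z$ on the infinitesimals. From now on, degrees of polynomials count $\eps,\eta,\zeta$ as variables and are taken to be at least $1$.

By B\'ezout's inequality \cite{Heintz}, intersecting with a hypersurface of degree $e$ multiplies $\Deg$ by at most $e$. Adding free coordinates, deleting irreducible components and taking the closure of a coordinate projection do not increase $\Deg$.

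\begin{lemma}\label{lem:limit}
There is an algebraic set $Z^\flat$ defined over $\K(\eps)$ which contains $\lim x$ for every real point $x\in Z$ bounded over $\R_1$. For all but finitely many $\eps_0$, its specialization $Z^\flat(\eps_0)$ has dimension at most $\dim Z$ and degree at most $\Deg Z$.
\end{lemma}

\begin{proof}
Every irreducible component of $\widetilde Z$ dominates $\C^3$. Intersect with $\zeta=0$ and keep the components dominating the $(\eps,\eta)$-plane. This lowers the dimension by one and does not raise the degree. It retains the points $\lim_\zeta x$, because $\eps,\eta$ are algebraically independent over $\C$. Now do the same with $\eta=0$.
\end{proof}

\subsection{Morse functions}

Let $M$ be a Nash submanifold of an affine space over a real closed field. Let $\varphi$ be a Nash function on $M$ whose critical points are non-degenerate, and whose sublevel sets $M_{\le c}$ are closed and bounded in the ambient space. The following facts are classical over the reals \cite{Milnor}, and hold in general by transfer.

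\begin{proposition}\label{prop:morse}\leavevmode
\begin{enumerate}
\item Suppose that $c'<c\le\infty$ and that $(c',c)$ contains no critical value. Two points of $M_{\le c'}$ in the same component of $M_{<c}$ lie in the same component of $M_{\le c'}$.
\item Let $\varphi(q)=c$. If $q$ is a local minimum, it is isolated in $M_{\le c}$. If $q$ is critical of index one, then $M_{<c}$ has two local components at $q$; for any $v$ on which the Hessian is negative, they are entered by arcs with tangent vectors $v$ and $-v$ respectively. In all other cases $M_{<c}$ has exactly one local component at $q$.
\end{enumerate}
\end{proposition}

We also use the semi-algebraic Sard theorem \cite[Chapter 5]{BPRbook}: the critical values of a Nash map to an affine space lie in the zero set of a non-zero polynomial.

\subsection{Computing with finite sets and curves}\label{sec:solve}

This subsection is needed only for the algorithmic half of Theorem~\ref{thm:main}.

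A \emph{parametrization} of a finite set $Z$ consists of a linear form $\mu$ injective on $Z$, together with the polynomials $\chi,\chi_1,\chi_2,\dots$ determined by
\begin{equation}\label{eqn:param}
\chi(U)=\prod_{x\in Z}(U-\mu(x)),\qquad
\frac{\chi_i(U)}{\chi(U)}=\sum_{x\in Z}\frac{x_i}{U-\mu(x)}.
\end{equation}
A curve is represented by a parametrization of its section by $\lambda=U_0$, where $\lambda$ is a generic linear form and $U_0$ is a new transcendental. For sets defined over $\bK$, the coefficients are rational functions of degree $O(\Deg Z)$ in $\eps,\eta,\zeta,U_0$; see \cite{Schost}. Indeed, $\chi$ is the normalized equation of a linear projection of $\widetilde Z$, and $-\chi_i$ is its derivative with respect to the $i$-th coefficient of $\mu$.

A solution of a square system is \emph{non-degenerate} if the Jacobian determinant does not vanish there. We use the following case of the main theorem of Giusti, Lecerf and Salvy \cite{GLS}.

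\begin{theorem}\label{thm:GLS}
Let $f_1,\dots,f_h,g$ be polynomials in $h$ variables over a field of characteristic zero, of degree at most $e$, given by a straight-line program of length $L$. Assume that the Jacobian determinant of the $f_i$ divides $g$. Let $\delta$ bound the degrees of the sets $\{f_1=\dots=f_i=0,\ g\ne0\}$ for $i\le h$. A probabilistic algorithm parametrizes the last of these sets with $(hLe\delta)^{O(1)}$ field operations and equality tests.
\end{theorem}

In the next proposition, \emph{polynomial cost} means a number of operations in $\K$ polynomial in the number of variables, the lengths of the programs, the degrees of the polynomials, and the values of $\Deg$ on the input sets. In (1), it may also be polynomial in the product of the degrees of the equations.

\begin{proposition}\label{prop:compute}
The following can be done probabilistically at polynomial cost, for data defined over $\bK$.
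\begin{enumerate}
\item Given a finite set of parameter values, $h$ equations in $h$ unknowns and an inequation, compute the non-degenerate solutions. If there are $h+1$ unknowns and the inequation forces the Jacobian to have rank $h$, compute the closure of the solution curve, or of its image under a coordinate projection contracting no component.
\item Compute unions, projections of finite sets, and the subset of a finite set where a polynomial does or does not vanish.
\item Intersect a curve with a hypersurface containing none of its components.
\item Compute $Z^\flat$ when $\dim Z\le1$.
\item Given $Z$ of dimension at most one over $\K(\eps)$, and finitely many points and polynomials over $\K$, compute $\eps_0>0$ in $\K$ and a decomposition of the real part of $Z(\eps)$ into points and open arcs, for $0<\eps\le\eps_0$. The pieces vary continuously with $\eps$. Their incidences with each other and with the given points, and the signs of the polynomials on them, are constant and are computed.
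\end{enumerate}
\end{proposition}

\begin{proof}
Consider a computation over a field of rational functions in boundedly many variables, using only field operations and equality tests. It follows the same branches after a generic rational specialization of these variables. If its output has polynomial degree, we can therefore run it at polynomially many generic points and interpolate. So in (1)--(3) it suffices to count operations in $\bK$ or $\bK(U_0)$.

For (1), adjoin the equation $\chi(U)=0$ and the equations expressing the parameters as polynomials in $U$ modulo $\chi$. For a curve, also adjoin $\lambda=U_0$, with $\lambda$ generic in the retained coordinates. Apply Theorem~\ref{thm:GLS}, bounding $\delta$ by B\'ezout's inequality. Part (2) consists of changes of $\mu$ and univariate gcd computations.

For (3) and (4) we use the usual formula for the limit of a one-parameter family of finite sets (compare \cite{Rouillier}). For generic $\mu$, a point escaping to infinity contributes a constant to the limit of $\chi_i/\chi$, and zero to the limit of $\chi'/\chi$. Hence the finite limit points correspond to the poles of the limit of $\chi'/\chi$, and their $i$-th coordinates are the quotients of the residues of the two limits. Applied at $\zeta=0$ and then at $\eta=0$, this gives (4). In (3), the curve is finite over the $U_0$-line. The relevant values of $U_0$ are the roots of the norm of the given polynomial, which is obtained from a resultant. Apply the formula modulo the square-free part of this norm, splitting it whenever a zero divisor appears, and then use (2).

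For (5), take a cylindrical decomposition of $(\eps,U_0,U)$-space adapted to the parametrization, the given points, and the given polynomials composed with the parametrization. The points of the curve where $\chi'$ vanishes are supplied by (3). Incidences can be tested one coordinate at a time. Each test is thus a first-order formula of polynomial size and degree, in boundedly many variables, with $\eps$ free. Cylindrical decomposition treats such formulas at polynomial cost \cite[Chapter 11]{BPRbook}. By Cauchy's bound, choose $\eps_0$ below the positive roots of all the resulting polynomials in $\eps$.
\end{proof}

\section{Proof of the main theorem}\label{sec:main}

In Sections~\ref{sec:charts}--\ref{sec:schedule}, polynomials have coefficients in $\K[\eps,\eta,\zeta]$, points have coordinates in $\bC$, and a point is \emph{real} if its coordinates are in $\bR$.

\subsection{Charts and polar charts}\label{sec:charts}

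\begin{definition}
Divide the variables into \emph{parameters} $Y$ and \emph{free variables} $X_1,\dots,X_h$. A \emph{chart} of dimension $n$ consists of polynomials $F=(F_{n+1},\dots,F_h)$ and $H$ such that
\[ \Delta=\det(\partial F_i/\partial X_j)_{n<i,j\le h} \]
divides $H$. (If $n=h$, then $\Delta=1$.) We denote by $\cX$ both the chart and the set $\{(y,x)\mid F=0,\ H\ne0\}$. For real $y$, we write $M_y$ for the set of real $x$ with $(y,x)\in\cX$.
\end{definition}

Let $\pi_m$ be the projection to the first $m$ free variables. Then $M_y$ is a Nash manifold and $\pi_n\colon M_y\to\bR^n$ is a local diffeomorphism. In these local coordinates, the partial derivatives of a rational function $G$ are
\[ \partial_jG=\frac1\Delta\det\frac{\partial(G,F_{n+1},\dots,F_h)}{\partial(X_j,X_{n+1},\dots,X_h)},\qquad 1\le j\le n. \]
Gradients and Hessians below refer to the $\partial_j$.

Regarding $X_1,\dots,X_m$ as further parameters turns $\cX$ into a chart $\cX[m]$ of dimension $n-m$. Its manifolds are the fibres of $\pi_m$ on the $M_y$.

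For $a\in\mathbb Q^n$ define the \emph{barrier}
\[ g_a=\sum_{j=1}^hX_j^2+H^{-2}-\sum_{j=1}^na_jX_j. \]
Its sublevel sets on $M_y$ are closed and bounded in $\bR^h$.

\begin{definition}
For $0\le m\le n$, the \emph{polar chart} $\Pol_m(\cX,a)$ has as equations $F$ and the polynomials $\Delta H^3\partial_jg_a$ for $m<j\le n$. Its inequation is $H\Delta'\ne0$, where $\Delta'$ is the Jacobian determinant of all these equations with respect to $X_{m+1},\dots,X_h$.
\end{definition}

This is a chart of dimension $m$ contained in $\cX$. At a point of $\cX$ satisfying its equations, we have
\[ \Delta'=\pm\Delta(\Delta H^3)^{n-m}\det(\partial_i\partial_jg_a)_{m<i,j\le n}. \]
So its points are exactly the non-degenerate critical points of $g_a$ on the fibres of $\pi_m$.

\begin{lemma}\label{lem:polar}
Fix a real $y$. For generic $a$ there is a non-zero polynomial $\rho$ on $\bR^m$ with the following property. If $\rho(b)\ne0$, then all critical points of $g_a$ on $M_y\cap\pi_m^{-1}(b)$ are non-degenerate, and every component of this fibre meets $\Pol_m(\cX,a)$.
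\end{lemma}

\begin{proof}
The map $M_y\to\bR^n$ given by
\[ x\mapsto(x_1,\dots,x_m,\partial_{m+1}g_0,\dots,\partial_ng_0) \]
has Jacobian determinant $\det(\partial_i\partial_jg_a)_{m<i,j\le n}$. Its critical values are zeros of a non-zero polynomial $\rho^*$. Take $\rho(b)=\rho^*(b,a_{m+1},\dots,a_n)$, which is non-zero for generic $a$. For the last assertion, note that $g_a$ attains a minimum on every component of the fibre.
\end{proof}

In particular, for generic $a$ the function $g_a$ is Morse on $M_y$, and $\Pol_0(\cX,a)$ meets every component of $M_y$.

\begin{definition}
Let $A\subset\cX$ be finite. An algebraic set $\Gamma\supset A$ \emph{links} $A$ in $\cX$ if, for each real $y$, any two points of $A$ lying in the same component of $\{y\}\times M_y$ are joined by a path in $\Gamma\cap(\{y\}\times M_y)$.
\end{definition}

\subsection{One round of the construction}\label{sec:round}

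Let $\cX$ be a chart of dimension $n\ge2$, and let $A\subset\cX$ be a finite set defined over $\bK$. Let $\cY$ be the projection of $A$ to the parameter space. \emph{All sets in this subsection are restricted to $y\in\cY$.} Fix integers
\[ n=n_0>n_1>\dots>n_\ell=1. \]

\medskip\noindent\emph{Step 1: a Morse function.}
Choose $a$ generic. Put $\varphi=g_a$ and $A_{\rm cr}=\Pol_0(\cX,a)$.

\medskip\noindent\emph{Step 2: the tower.}
Introduce a variable $T$, and order the free variables as $T,X_1,\dots,X_h$. Let $\cX^0$ be the $n$-dimensional chart with equations $H^2(\varphi-T)$ and $F$, whose inequation is $H$ times their Jacobian determinant with respect to $X_n,\dots,X_h$. It is the graph of $\varphi$ over $\{\partial_n\varphi\ne0\}$. For generic $a^1,\dots,a^\ell$, put
\[ \cX^i=\Pol_{n_i}(\cX^{i-1},a^i),\qquad 1\le i\le\ell. \]
Here each chart uses its own barrier. On these charts, $T$ is the first coordinate of every projection $\pi_{n_i}$.

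Let $\Gamma'$ be the Zariski closure of the curve $\cX^\ell$. The set $\Gamma'\setminus\cX^\ell$ is finite. Keep its points with $H\ne0$, forget $T$, and call the result $A_{\rm end}\subset\cX$.

\medskip\noindent\emph{Step 3: directions.}
Let $\Lambda=\Lambda_0^{\mathsf t}\Lambda_0$, where $\Lambda_0$ is a generic $n\times n$ matrix. A \emph{direction} is a triple $(y,q,v)$ of one of two kinds:
\begin{itemize}
\item $(y,q)\in A\cup A_{\rm end}$ and $v=-\nabla\varphi(q)$;
\item $(y,q)\in A_{\rm cr}$ and, for some $\xi$, the pair $(v,\xi)$ is a non-degenerate solution of
\begin{equation}\label{eqn:eigen}
\operatorname{Hess}\varphi(q)\,v=\xi\Lambda v,\qquad v^{\mathsf t}\Lambda v=1.
\end{equation}
\end{itemize}

\medskip\noindent\emph{Step 4: exit points.}
Choose $w\in\mathbb Q^n$ generic. For each direction $(y,q,v)$, consider the smooth curve
\begin{equation}\label{eqn:parabola}
\{(\tau,x)\mid (y,x)\in\cX,\ \pi_n(x)=\pi_n(q)+\tau v+\tau^2w\}.
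\end{equation}
Let $\Gamma''$ be the closure of the union of the images of these curves in $(y,x)$-space. Choose $u\in\mathbb Q$ generic, and add to \eqref{eqn:parabola} the equation
\begin{equation}\label{eqn:exit}
\sum_{j=1}^n(v_j+2\tau w_j)\,\partial_j\varphi(x)=u\,(\varphi(x)-\varphi(q)),
\end{equation}
with denominators cleared. The points $(y,x)$ arising from non-degenerate solutions are the \emph{exit points}.

\medskip\noindent\emph{Step 5: the fibres.}
For $0\le i\le\ell$, let $Z_i$ be the set of $(y,z)\in\cX^i$ such that
\[ \pi_{n_i}(z)=\pi_{n_i}(\varphi(x),x)\quad\text{for some exit point }(y,x). \]
Each $Z_i$ is finite, and $Z_{i-1}\cup Z_i\subset\cX^{i-1}$. Note that $Z_i$ is defined directly from the exit points, and not from $Z_{i-1}$.

\medskip
No step selects real solutions, so all these sets are defined over $\bK$.

\begin{proposition}\label{prop:round}
For $1\le i\le\ell$, let $\Gamma_i$ link $Z_{i-1}\cup Z_i$ in the chart $\cX^{i-1}[n_i]$, which has dimension $n_{i-1}-n_i$. Let $\Gamma$ be the union of $A$, $\Gamma''$, and the closures of the projections of $\Gamma',\Gamma_1,\dots,\Gamma_\ell$ forgetting $T$. Then $\Gamma$ links $A$ in $\cX$.
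\end{proposition}

Since $\cY$ is finite, we may fix a real $y\in\cY$ and drop it from the notation. Write $M$ and $M^i$ for the real manifolds of $\cX$ and $\cX^i$. We identify $M^i$ with a subset of $M$ by forgetting $T$. A \emph{node} is a point of $M$ belonging to $A\cup A_{\rm cr}\cup A_{\rm end}$. By Lemma~\ref{lem:polar}, $\varphi$ is Morse on $M$, and all its critical points are nodes.

\begin{lemma}\label{lem:across}
There is a semi-algebraic set $W\subset M$ of dimension less than $n$ such that every real exit point $x\notin W$ is joined to a node by a path in $\Gamma\cap M_{\le\varphi(x)}$.
\end{lemma}

\begin{proof}
Let $\rho_i$ be the polynomial given by Lemma~\ref{lem:polar} for the passage from $\cX^{i-1}$ to $\cX^i$. Let $W$ consist of the $x\in M$ such that $\partial_n\varphi(x)=0$, or $\rho_i(\pi_{n_i}(\varphi(x),x))=0$ for some $i$. The generic number $a_n$ is a regular value of $\partial_ng_0$, so the first condition defines a set of dimension less than $n$. Outside that set, $(\varphi,x_1,\dots,x_{n-1})$ are local coordinates. Hence $\dim W<n$.

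Let $x\notin W$ be a real exit point, and put $z^0=(\varphi(x),x)\in Z_0$. Suppose we have a real point $z^{i-1}\in Z_{i-1}$ whose first $n_{i-1}$ coordinates are those of $z^0$. It lies in the fibre of $M^{i-1}$ over $b=\pi_{n_i}(z^0)$, and $\rho_i(b)\ne0$. So the component of this fibre through $z^{i-1}$ contains a point $z^i\in M^i$, and $z^i\in Z_i$ by definition. The set $\Gamma_i$ joins $z^{i-1}$ to $z^i$ inside the fibre, on which $T$ is constant. By induction, $x$ is joined to $z^\ell\in M^\ell$ within $\Gamma$ and within its level set.

The function $T$ is a local coordinate on the curve $M^\ell$. The component through $z^\ell$ is therefore a graph over an open interval of the $T$-axis. Follow it in the direction of decreasing $T$. It stays in the closed bounded set $M_{\le\varphi(x)}$, so it has a limit point $q\in M$. The point $(\varphi(q),q)$ lies in $\Gamma'$. It does not lie in $\cX^\ell$, since otherwise the component would extend further. Hence $q\in A_{\rm end}$.
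\end{proof}

\begin{lemma}\label{lem:down}
Let $q$ be a node and $c=\varphi(q)$. Let $D$ be a component of $M_{<c}$ whose closure contains $q$. Then $q$ is joined to a node of $D$ by a path in $\Gamma\cap M$.
\end{lemma}

\begin{proof}
For a real direction $(q,v)$, the component through $(0,q)$ of the real part of \eqref{eqn:parabola} is the graph of a Nash map $\gamma\colon(\alpha,\beta)\to M$, with $\alpha<0<\beta$. We first choose $v$ so that $\gamma(\tau)\in D$ for small $\tau>0$.

If $q$ is not critical, then $v=-\nabla\varphi(q)$ works, by Proposition~\ref{prop:morse}(2). Suppose $q$ is critical. Its index is positive, since $q$ is in the closure of $D$. The Hessian is invertible, so its eigenvalues relative to the generic positive definite matrix $\Lambda$ are distinct. (To see that the discriminant is not identically zero, take $\Lambda$ diagonal in an orthonormal eigenbasis of the Hessian.) The solutions of \eqref{eqn:eigen} are therefore real and non-degenerate. Some solution has $\xi<0$. Then the Hessian is negative on $v$, and both $v$ and $-v$ are directions. By Proposition~\ref{prop:morse}(2), one of them works.

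Put $f(\tau)=c-\varphi(\gamma(\tau))$. It is positive for small $\tau>0$. Suppose it were positive on all of $(0,\beta)$. Then $\gamma$ would stay in $M_{\le c}$. Since $w\ne0$, the number $\beta$ would be finite, and $\gamma$ would have a limit in $M$ at $\beta$. It would then extend beyond $\beta$, a contradiction. So $f$ has a first positive zero $\tau^*<\beta$, and $\gamma$ maps $(0,\tau^*)$ into $D$.

The function $f'/f$ tends to $+\infty$ at $0$ and to $-\infty$ at $\tau^*$. It therefore takes the value $u$ at some $\tau_0\in(0,\tau^*)$, and this is equation \eqref{eqn:exit}.

It remains to use the genericity of $w$ and $u$. The set $\pi_n(W)$ lies in a hypersurface. For generic $w$, the point $\pi_n(q)+v+w$ is outside that hypersurface, so the parabola meets it only finitely often. Hence $\gamma(\tau)\in W$ for only finitely many $\tau$. A generic $u$ is neither a value of $f'/f$ at one of these, nor a critical value of $f'/f$. Thus $\gamma(\tau_0)\notin W$, and $\tau_0$ is a simple zero of $f'-uf$. As $\tau$ is a local coordinate on \eqref{eqn:parabola}, the point $\gamma(\tau_0)$ is an exit point.

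Follow $\gamma$ from $q$ to $\gamma(\tau_0)$, inside $\Gamma''$, and continue by Lemma~\ref{lem:across}. After leaving $q$ the path stays in $M_{<c}$, and hence in $D$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:round}]
Call two nodes \emph{equivalent} if they are equal or are joined by a path in $\Gamma\cap M$. We show, by induction over the finitely many values $c$ of $\varphi$ at nodes, that the nodes in a component of $M_{\le c}$ are all equivalent.

By induction and Proposition~\ref{prop:morse}(1), the nodes in a component of $M_{<c}$ are equivalent. By Proposition~\ref{prop:morse}(2), a component of $M_{\le c}$ is either a single point or a connected union of closures of components of $M_{<c}$. Two such closures can meet only at critical points of index one, and these are nodes. By Lemma~\ref{lem:down}, a node at level $c$ is equivalent to the nodes of every component of $M_{<c}$ adjacent to it. This completes the induction.

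Finally, apply Proposition~\ref{prop:morse}(1) with $c=\infty$ and $c'$ the largest value at a node.
\end{proof}

\subsection{Choosing the lengths of the towers}\label{sec:schedule}

Let $r$ and $\kappa$ be as in Theorem~\ref{thm:main}. Note that $\kappa\ge2$.

\begin{proposition}\label{prop:chart}
Let $\cX$ be a chart of dimension at most $k'$, in $k$ free variables and without parameters. Suppose that its polynomials have degree at most $e$, and that the product of the degrees of its equations is at most $E$. Every finite set $A\subset\cX$ defined over $\bK$ is linked in $\cX$ by an algebraic set $\Gamma$, defined over $\bK$, with $\dim\Gamma\le1$ and
\[ \Deg\Gamma\le\Deg A\cdot\bigl(E\,e^{k'}k^{\kappa k'}\bigr)^{O(r)}. \]
A probabilistic algorithm computes $\Gamma$ at a cost polynomial in this bound and in the length of a straight-line program for the chart.
\end{proposition}

\begin{proof}
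For $j\ge0$, put
\[ \ell_j=\kappa^{2^{\lfloor j/2\rfloor}},\qquad L_j=\ell_0\cdots\ell_{j-1},\qquad m_j=\lceil k'/L_j\rceil. \]
Thus the sequence $(\ell_j)$ is $\kappa,\kappa,\kappa^2,\kappa^2,\kappa^4,\kappa^4,\dots$, and
\begin{equation}\label{eqn:L}
L_{2t}=\kappa^{2^{t+1}-2},\qquad L_{2t+1}=\kappa^{3\cdot2^t-2}.
\end{equation}

We apply Proposition~\ref{prop:round} recursively, so that a chart at depth $j$ has dimension $n\le m_j$. If $n\le1$, the closure of the part of the chart over $\cY$ links the given points, and we stop. Otherwise, since $m_j\le\ell_jm_{j+1}$, we can choose a tower of length at most $\ell_j$ with all gaps $n_{i-1}-n_i$ at most $m_{j+1}$. By \eqref{eqn:L} we have $L_{2r}\ge\kappa^{2^r}>k'$. Hence the first index $J$ with $m_J=1$ satisfies $J\le2r$. Each round adds one free variable and turns at least one into a parameter, so there are never more than $k+1$ free variables.

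Let $e_j$ and $E_j$ be bounds, at depth $j$, for the degrees of the polynomials of a chart and for the product of the degrees of its equations. Forming a polar chart, a gradient or a Hessian multiplies degrees by at most $k^{O(1)}$. A whole tower adds only $n$ equations: one for $T$, and $n-1$ polar equations. We may therefore take $e_0=e$, $E_0=E$, and
\[ e_{j+1}=k^{c\ell_j}e_j,\qquad E_{j+1}=E_j\,e_{j+1}^{m_j}, \]
where the absolute constant $c$ is chosen so that $e_{j+1}$ bounds every polynomial used at depth $j$.

For $j<J$ we have $m_j\le2k'/L_j$. Also $L_j\ge2^j$ and $\ell_0+\dots+\ell_j\le4\ell_j$, while \eqref{eqn:L} gives
\[ \sum_{j\ge0}\frac{\ell_j}{L_j}=\kappa+2\sum_{t\ge1}\kappa^{2-2^t}\le\kappa+3. \]
Consequently,
\begin{align*}
\log\frac{E_J}{E}&\le\sum_{j<J}\frac{2k'}{L_j}\bigl(\log e+4c\,\ell_j\log k\bigr)\\
&\le4k'\log e+8c(\kappa+3)k'\log k.
\end{align*}
So $E_j\le E^*$ for all $j\le J$, where $E^*=E\,e^{4k'}k^{O(\kappa k')}$.

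Now consider a round at depth $j$, with marked set $A'$. Each of the sets $\Gamma',\Gamma'',Z_0,\dots,Z_\ell$ is obtained from $A'$ by adding coordinates, projecting, deleting components, taking boundedly many unions, and imposing equations. The equations $F$ are imposed at most three times in succession: once in Step 1 or 2, once in Step 4, and once in Step 5. Besides these, there are $O(m_j)$ equations of degree at most $e_{j+1}$. So each of these sets has $\Deg$ at most
\[ \Deg A'\cdot E_j^3\,e_{j+1}^{O(m_j)}\le\Deg A'\cdot(E^*)^{O(1)}. \]
A round makes at most $k$ recursive calls, and the depth is at most $2r$. The bound on $\Deg\Gamma$ follows.

Differentiation and division-free evaluation of determinants \cite{Berk} multiply the length of a program by $k^{O(1)}$. Over the whole recursion the length grows by a factor $k^{O(\ell_0+\dots+\ell_{J-1})}\le(E^*)^{O(1)}$. All the finite sets, and the projections of the curves to the original variables, are computed by Proposition~\ref{prop:compute}(1)--(3). The input and output of each call obey the degree bounds just proved, which gives the stated cost.
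\end{proof}

\subsection{Approximating the variety by charts}

Put
\[ Q=\sum_{F\in\cQ}F^2,\qquad
G=\Bigl(1-\eps^2\sum_jX_j^2\Bigr)\prod_{P\in\cP}(P^2-\eps^2)(P^2-\eta^2). \]
Choose $b\in\mathbb Q^k$ generic. For $I\subset\{1,\dots,k\}$ with $|I|\le k'$, let
\[ \Delta_I=\det(\partial^2Q/\partial X_i\partial X_j)_{i,j\notin I}. \]
With the variables indexed by $I$ listed first, the conditions
\[ \frac{\partial Q}{\partial X_j}=\zeta b_j\quad(j\notin I),\qquad \Delta_I\,(Q-\zeta)\,G\ne0 \]
define a chart $\cX_I$ of dimension $|I|$. Let $M_I\subset\bR^k$ be its real manifold. In Proposition~\ref{prop:chart} we may take
\begin{equation}\label{eqn:initial}
E=(2d_0)^k\le B,\qquad e=O(ksd).
\end{equation}

\begin{lemma}\label{lem:approx}
Let $x\in\Ext(V,\bR)$ be bounded over $\R$. There are $I$ and $z\in M_I$ with $|z-x|<\eta^2$ and $Q(z)<\zeta$.
\end{lemma}

\begin{proof}
Write $x_I$ for the coordinates indexed by $I$. The map
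\[ x\mapsto\bigl(x_I,(\partial Q/\partial X_j)_{j\notin I}\bigr) \]
has Jacobian determinant $\pm\Delta_I$. Its critical values are zeros of a non-zero polynomial $\rho_I$ over $\R$. As $b$ is generic, $\rho_I(X_I,(Ub_j)_{j\notin I})$ is a non-zero polynomial in $X_I$ and $U$.

Let $V^\circ$ be the set of $x'\in V$ for which there is an $I$, with $|I|\le k'$, satisfying two conditions:
\begin{itemize}
\item projection to $\R^I$ maps a neighbourhood of $x'$ in $V$ homeomorphically onto an open set;
\item $\rho_I(x'_I,(Ub_j)_{j\notin I})$ is a non-zero polynomial in $U$.
\end{itemize}
In a Nash stratification of $V$, the strata open in $V$ have dense union, and each is locally a graph over a coordinate subspace. So $V^\circ$ contains a dense open semi-algebraic subset $V'$ of $V$.

A polynomial over $\R$ has only finitely many level sets with non-empty interior in $V$. By transfer, no further such levels appear over $\R_2$. Since $\eps,\eta\notin\R$, the set $\{G\ne0\}$ is dense in $\Ext(V,\R_2)$. Hence there is $x'\in\Ext(V',\R_2)$ with $G(x')\ne0$ and $|x'-\lim_\zeta x|<\eta^2/2$. Let $I$ be an index set for $x'$.

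The point $x'$ is an isolated zero of $Q$ in the subspace $X_I=x'_I$. In that subspace, choose a closed ball centred at $x'$, with radius in $\R_2$, containing no other zero. Let $z$ minimize $Q(X)-\zeta\,b\cdot(X-x')$ on the extension of the ball to $\bR$. Then
\[ 0\le Q(z)\le\zeta\,b\cdot(z-x'). \]
It follows that $\lim_\zeta z=x'$, and then that $Q(z)<\zeta$ and $G(z)\ne0$. As $z$ is interior to the ball, it satisfies the equations of $\cX_I$. Finally, $\rho_I(z_I,(\zeta b_j)_{j\notin I})\ne0$, because $z_I=x'_I$ and $\zeta$ is transcendental over $\R_2$. Hence $\Delta_I(z)\ne0$.
\end{proof}

Different components of the $M_I$ may meet in the limit, so we mark points that record this. Let $A\subset\C^k$ be finite and defined over $\K$. Form the following charts:
\begin{itemize}
\item for each pair $I,I'$, the product $\cX_I\times\cX_{I'}$, with the extra inequation $\sum_j(X_j-X'_j)^2\ne\eta^2$;
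\item for each $I$, the chart $\cX_I$ with a parameter $Y\in A$, and the extra inequation $\sum_j(X_j-Y_j)^2\ne\eta^2$.
\end{itemize}
Apply $\Pol_0$ to each, with a generic barrier. Let $A_I\subset\cX_I$ consist of all projections of the resulting points to a factor $\cX_I$. We call its elements \emph{marks}. By \eqref{eqn:initial} and B\'ezout's inequality,
\begin{equation}\label{eqn:marks}
\sum_I\Deg A_I\le(|A|+1)\,N^{O(1)}.
\end{equation}

Call a component of some $M_I$ a \emph{sheet}; its marks are its points in $A_I$. Since $\Pol_0$ meets every component of the real manifold of a chart, we have:
\begin{enumerate}
\item[(M1)] If two sheets, possibly equal, contain points at distance less than $\eta$, then they contain marks at distance less than $\eta$.
\item[(M2)] If a sheet contains a point at distance less than $\eta$ from a real point of $A$, then it contains such a mark.
\end{enumerate}

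\begin{lemma}\label{lem:glue}
Let $\Gamma_I$ link $A_I$ in $\cX_I$ for each $I$, and let $S$ be $\cP$-locally closed.
\begin{enumerate}
\item The set $(\bigcup_IA_I)^\flat$ meets $\Ext(D,\R_1)$ for every component $D$ of $S$.
\item Any two points of $A$ in the same component of $S$ are joined by a path in $(\bigcup_I\Gamma_I)^\flat\cap\Ext(S,\R_1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
In \eqref{eqn:S}, replace each atom $\pm P\ge0$ by $\pm P>-\eta$, and each atom $\pm P>0$ by $\pm P>\eps$. Replace the condition $x\in V$ by $Q(x)<\zeta$ and $|x|<1/\eps$. This defines a set $S^+\subset\bR^k$.

The formulas contain no negations, so $\lim S^+\subset\Ext(S,\R_1)$. Since $(Q-\zeta)G$ does not vanish on sheets, each sheet is contained in $S^+$ or disjoint from it. Call it \emph{admissible} in the first case.

Let $\gamma\subset S$ be closed, bounded, connected and semi-algebraic. The formula $\Psi$ remains true on $\gamma$ when its zeros on the right-hand sides are replaced by some positive element of $\R$. The polynomials in $\cP$ have Lipschitz constants in $\R$ near $\gamma$. So for $x\in\Ext(\gamma,\bR)$, the point $z$ given by Lemma~\ref{lem:approx} lies in $S^+$. Thus every point of $\Ext(\gamma,\bR)$ is within $\eta^2$ of an admissible sheet.

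For (1), take $\gamma$ to be a point of $D$. The limit of a nearby admissible sheet is connected and contains this point, so it lies in $\Ext(D,\R_1)$. By (M1), the sheet has a mark.

For (2), take $\gamma$ to be a path between the two points $p,p'$. The open $\eta/2$-neighbourhoods of the finitely many admissible sheets cover the connected set $\Ext(\gamma,\bR)$. So there is a chain of admissible sheets $D_1,\dots,D_t$ such that consecutive terms of
\[ p,\ D_1,\ \dots,\ D_t,\ p' \]
are at distance less than $\eta$. By (M1) and (M2), each of these proximities is realized by marks. Inside each $D_i$, join the two marks so obtained by a path in the appropriate $\Gamma_I$. The limits of these paths are connected subsets of $(\bigcup_I\Gamma_I)^\flat\cap\Ext(S,\R_1)$. Consecutive limits meet, the first contains $p$, and the last contains $p'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
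For the degree bound alone we may take $\K=\R$.

First construct the marks with $A$ replaced by the empty set. By Lemma~\ref{lem:glue}(1), specializing $(\bigcup_IA_I)^\flat$ at a sufficiently small $\eps_0>0$ gives a set $A_0$ meeting every component of every $\cP$-locally closed set. By Lemma~\ref{lem:limit} and \eqref{eqn:marks}, it has $N^{O(1)}$ points.

Next construct the marks for $A\cup A_0$. Proposition~\ref{prop:chart}, together with \eqref{eqn:initial} and \eqref{eqn:marks}, gives linking sets $\Gamma_I$ with
\[ \sum_I\Deg\Gamma_I\le(\nu+1)\,N^{O(r)}. \]
There are only finitely many sets $S$ and pairs of points of $A\cup A_0$. So the paths in Lemma~\ref{lem:glue}(2) specialize to paths in $S$ at every sufficiently small $\eps_1>0$. Put
\[ \Gamma=A\cup A_0\cup\Bigl(\bigcup_I\Gamma_I\Bigr)^\flat(\eps_1). \]
By Lemma~\ref{lem:limit}, it has the required dimension and degree. For a given $S$, take the union of those components of $\Gamma\cap S$ that meet $A\cup A_0$. Each component of $S$ contains exactly one of them, so this union is a roadmap of $S$ through $A\cap S$.

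For the algorithm, the marks and the sets $\Gamma_I$ are computed by Propositions~\ref{prop:compute} and~\ref{prop:chart}, and their limits by Proposition~\ref{prop:compute}(4). Part (5) of that proposition, applied with the polynomials $\cP\cup\{Q\}$, provides $\eps_0$ and $\eps_1$. These values are small enough, because the pieces vary continuously, with constant signs and incidences, on $(0,\eps_0]$ and $(0,\eps_1]$ respectively. The same part provides the final decomposition.
\end{proof}

\section{Applications}\label{sec:app}

Taking $k'=k$, $d_0=d$ and $\cP=\emptyset$ in Corollary~\ref{cor:main} gives the following statement, which should be compared with \cite{BR,SS17}.

\begin{corollary}
Let $V\subset\R^k$ be any algebraic set defined by polynomials of degree at most $d$, where $k\ge4$, and fix $0<\theta<1$. Any two points in the same component of $V$ are joined in $V$ by a path lying on an algebraic curve of degree at most
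\[ \min\Bigl\{(kd)^{O(k\log\log k)},\ 2^{O(k^{1+\theta})}d^{O(k)}\Bigr\}, \]
where the constants in the second bound depend only on $\theta$. A probabilistic algorithm counts the components of $V$, decides whether two given points lie in the same one, and if so finds such a path. Its cost is polynomial in this bound and in the size of the input.
\end{corollary}

The use of the real dimension is relevant to motion planning. The configuration space of a bar-and-joint linkage is defined by quadratic equations in the $k$ coordinates of its joints. It is often singular, and its real dimension $k'$, the number of degrees of freedom, can be much smaller than $k$. Suppose that the free configurations form a $\cP$-locally closed set, where $\cP$ consists of $s$ polynomials of degree at most $d$, with $d\ge2$. If $k'\le k^{1-\theta}$, then Corollary~\ref{cor:main}(3) solves the motion planning problem at a cost polynomial in the size of the input and in
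\[ 2^k(sd)^{k'}. \]
This is polynomial in the Barone--Basu bound \eqref{eqn:BB} for the number of components. The algorithm of \cite{BPR00} has complexity $s^{k'+1}d^{O(k^2)}$ on the same problem.

\begin{thebibliography}{99}

\bibitem{BB} S. Barone and S. Basu, \emph{Refined bounds on the number of connected components of sign conditions on a variety}, Discrete Comput. Geom. \textbf{47} (2012), 577--597.

\bibitem{BPR97} S. Basu, R. Pollack and M.-F. Roy, \emph{On computing a set of points meeting every cell defined by a family of polynomials on a variety}, J. Complexity \textbf{13} (1997), 28--37.

\bibitem{BPR00} S. Basu, R. Pollack and M.-F. Roy, \emph{Computing roadmaps of semi-algebraic sets on a variety}, J. Amer. Math. Soc. \textbf{13} (2000), 55--82.

\bibitem{BPRbook} S. Basu, R. Pollack and M.-F. Roy, \emph{Algorithms in real algebraic geometry}, 2nd ed., Springer, 2006.

\bibitem{BR} S. Basu and M.-F. Roy, \emph{Divide and conquer roadmap for algebraic sets}, Discrete Comput. Geom. \textbf{52} (2014), 278--343.

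\bibitem{BRSS} S. Basu, M.-F. Roy, M. Safey El Din and \'E. Schost, \emph{A baby step--giant step roadmap algorithm for general algebraic sets}, Found. Comput. Math. \textbf{14} (2014), 1117--1172.

\bibitem{Berk} S. J. Berkowitz, \emph{On computing the determinant in small parallel time using a small number of processors}, Inform. Process. Lett. \textbf{18} (1984), 147--150.

\bibitem{Canny} J. Canny, \emph{The complexity of robot motion planning}, MIT Press, 1988.

\bibitem{GLS} M. Giusti, G. Lecerf and B. Salvy, \emph{A Gr\"obner free alternative for polynomial system solving}, J. Complexity \textbf{17} (2001), 154--211.

\bibitem{GV} D. Grigoriev and N. Vorobjov, \emph{Counting connected components of a semialgebraic set in subexponential time}, Comput. Complexity \textbf{2} (1992), 133--186.

\bibitem{Heintz} J. Heintz, \emph{Definability and fast quantifier elimination in algebraically closed fields}, Theoret. Comput. Sci. \textbf{24} (1983), 239--277.

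\bibitem{HRSS} H. Hong, J. Rohal, M. Safey El Din and \'E. Schost, \emph{Connectivity in semi-algebraic sets I}, preprint, 2020.

\bibitem{Kh} A. G. Khovanski{\u\i}, \emph{Fewnomials}, American Mathematical Society, 1991.

\bibitem{Milnor} J. Milnor, \emph{Morse theory}, Princeton University Press, 1963.

\bibitem{PSS} R. Pr\'ebet, M. Safey El Din and \'E. Schost, \emph{Computing roadmaps in unbounded smooth real algebraic sets I: connectivity results}, J. Symbolic Comput. \textbf{120} (2024); \emph{II: algorithm and complexity}, preprint, 2024.

\bibitem{Rouillier} F. Rouillier, \emph{Solving zero-dimensional systems through the rational univariate representation}, Appl. Algebra Engrg. Comm. Comput. \textbf{9} (1999), 433--461.

\bibitem{SS11} M. Safey El Din and \'E. Schost, \emph{A baby steps/giant steps probabilistic algorithm for computing roadmaps in smooth bounded real hypersurface}, Discrete Comput. Geom. \textbf{45} (2011), 181--220.

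\bibitem{SS17} M. Safey El Din and \'E. Schost, \emph{A nearly optimal algorithm for deciding connectivity queries in smooth and bounded real algebraic sets}, J. ACM \textbf{63} (2017), Article 48.

\bibitem{Schost} \'E. Schost, \emph{Computing parametric geometric resolutions}, Appl. Algebra Engrg. Comm. Comput. \textbf{13} (2003), 349--393.

\bibitem{SchSh} J. T. Schwartz and M. Sharir, \emph{On the ``piano movers'' problem II}, Adv. in Appl. Math. \textbf{4} (1983), 298--351.

\end{thebibliography}

\end{document}
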